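\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\U}{U}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\begin{abstract}
A difference field is a field $K$ with a distinguished endomorphism $\sigma$. Hrushovski's amalgamation method yields strongly minimal Steiner systems and many strongly minimal expansions of algebraically closed fields. We prove that no method can yield a new strongly minimal difference field: if $(K,\sigma)$ is infinite and superstable, then $\sigma$ is a power of the Frobenius map (the identity in characteristic $0$). In characteristic $p$ we prove more. If $(K,\sigma)$ does not have the independence property, then $\sigma$ is a power of Frobenius up to an automorphism of finite order. Thus a Desarguesian plane has no superstable expansion by a new collineation, and every simple definable linear group over a field of finite Morley rank and characteristic $p$ is Zariski closed.
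\end{abstract}

\title{Strongly Minimal Difference Fields: Only Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Hrushovski's refutation \cite{Hru93} of Zilber's conjecture replaced a short list of strongly minimal sets by a method for making them. One chooses a predimension, amalgamates finite structures, and bounds the number of realizations of each configuration of dimension zero by a function $\mu$, which can be chosen almost at will. In this way Baldwin \cite{Bal94} built a non-Desarguesian plane of Morley rank $2$, and Baldwin and Paolini \cite{BP} built strongly minimal Steiner $k$-systems for every $k$. The latter paper proposes a search for other exotic strongly minimal sets that have an independent mathematical meaning.

The method also works over a field. Without losing finite Morley rank, an algebraically closed field can be given a second field structure \cite{Hru92}, a distinguished subset \cite{BH}, an additive subgroup in characteristic $p$ \cite{BMZ}, or a multiplicative subgroup in characteristic $0$ \cite{BHMW}. The most classical addition to a field, an automorphism, is missing from this list.

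\begin{question}\label{mainq}
Can an infinite field of finite Morley rank, for instance a strongly minimal field, have a definable automorphism that is not a power of Frobenius?
\end{question}

For linear spaces, this asks whether a new collineation can be added to a Desarguesian plane of finite Morley rank. For groups, it asks whether a simple algebraic group can acquire definable automorphisms or representations that algebraic geometry does not see. The first restrictions on such an automorphism date from the 1980s \cite{PoiBook,Hru89}. To our knowledge the question has remained open even for strongly minimal fields.

We show that the answer is no, and that in positive characteristic the reason has nothing to do with rank. Write $\phi$ for the Frobenius map $x\mapsto x^p$. A structure is NIP if no formula has the independence property in it; every stable structure is NIP. Our main results are the following.

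\begin{itemize}
\item {\bf Theorem~\ref{main}}: Let $\sigma$ be an endomorphism of an infinite field $K$ of characteristic $p$. If $(K,\sigma)$ is NIP, then $\sigma^k=\phi^{km}$ for some integers $k\geq 1$ and $m$. If $K$ is also separably closed, then $\sigma=\phi^m$.
\item {\bf Conclusion~\ref{super}}: Every definable endomorphism of an infinite field in a superstable structure is a power of Frobenius, or the identity in characteristic $0$. This answers Question~\ref{mainq}.
\item {\bf Corollaries~\ref{plane} and~\ref{closed}}: A collineation that keeps an infinite Desarguesian plane superstable is already definable in the plane. Over a field of finite Morley rank and characteristic $p$, every simple definable subgroup of $\GL_n$ is Zariski closed.
\end{itemize}

Earlier work reduced Question~\ref{mainq} to arithmetic. In a field of finite Morley rank, a definable automorphism with infinite fixed field is trivial \cite[Chapter 3]{PoiBook}. Hrushovski \cite{Hru89} extended this to superstable fields. That settles characteristic $0$. In characteristic $p$ it shows that $\sigma$ is determined by its action on the algebraic closure $\FF$ of $\FF_p$, that is, by an element of $\hat\ZZ$. Wagner's work \cite{Wag01} implies that in finite rank $(\FF,\sigma)$ is even an elementary substructure of $(K,\sigma)$. What remained was to exclude the continuum many elements of $\hat\ZZ-\ZZ$.

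The key ingredient is an observation about these elements. By Dirichlet's approximation theorem, {\em every} $\sigma\in\hat\ZZ-\ZZ$ agrees with some $\phi^s$ on a field $\FF_{p^n}$ for which both $|s|$ and $n/|s|$ are large (Lemma~\ref{approx}). Since $|s|$ is large, the equation $\sigma(x)+x^p+tx=0$, read as a polynomial equation, has room for many solutions. Since $n/|s|$ is large, Weil's bound places as many of them as we wish inside $\FF_{p^n}$, where that reading is correct. So the number of solutions, which a Hrushovski construction would have to bound by $\mu$, is already unbounded over $\FF$. A bilinear form on the solutions then gives the independence property, by a formula whose meaning does not change in any larger difference field.

Several of our tools have precedents. The bilinear form is the pairing between an additive polynomial and its adjoint studied by Poonen \cite{Poo} and Elkies \cite{Elk}. Chatzidakis and Hrushovski \cite{CH} used a form of this kind to find unstable modular groups in existentially closed difference fields of characteristic $p$. There existential closedness supplies the solutions; here they must be found for an arbitrary $\sigma$. Galois groups of trinomials like ours were computed by Abhyankar \cite{Abh}. Point counting in $(\FF_{p^n},\phi^s)$ is developed in general by Hils, Hrushovski, Ye and Zou \cite{HHYZ}; we need only one explicit family of curves. Finally, Lemma~\ref{onto} adapts the argument of Kaplan, Scanlon and Wagner \cite{KSW} on Artin--Schreier extensions. We prove what we use of all this, except for the statements labelled as Facts.

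Section~\ref{back} collects background. Section~\ref{context} studies the trinomial and its adjoint, and Section~\ref{finite} transfers the results to finite fields. Section~\ref{class} proves the main theorems. Section~\ref{further} gives the applications to planes and linear groups and discusses the hypotheses.

\section{Independence, Superstable Fields and Curves}\label{back}

\begin{notation}
{\rm Throughout, $p$ is a prime and $\FF$ is an algebraic closure of $\FF_p$. In characteristic $p$, a {\em power of Frobenius} is a map $\phi^m$ with $m\in\ZZ$. Every field endomorphism commutes with $\phi$ and extends uniquely to the perfect hull; equations involving negative powers of $\phi$ are read there. `Definable' allows parameters and imaginaries. We write $\delta_{ij}$ for the Kronecker symbol.}
\end{notation}

\subsection{The Independence Property}

A formula $\theta(x;\overline{y})$ has the {\em independence property} if for every $k$ there are $\overline{b}_1,\dots,\overline{b}_k$ and elements $a_S$, for $S\subseteq\{1,\dots,k\}$, such that $\theta(a_S;\overline{b}_j)$ holds exactly when $j\in S$. We use the criterion of Baldwin and Saxl \cite{BS}.

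\begin{definition}
Suppose $\theta(x;\overline{b})$ defines an additive subgroup of a field $K$ for every $\overline{b}$. A {\em $k$-pattern} for $\theta$ consists of $x_1,\dots,x_k\in K$ and $\overline{b}_1,\dots,\overline{b}_k$ such that $\theta(x_i;\overline{b}_j)$ holds if and only if $i\neq j$.
\end{definition}

\begin{lemma}\label{pattern}
If $\theta$ has $k$-patterns for arbitrarily large $k$, then it has the independence property.
\end{lemma}

\begin{proof}
Take $a_S=\sum_{i\notin S}x_i$.
\end{proof}

\begin{fact}[{\cite[Section 4]{KSW}}]\label{ksw}
Let $E$ be an infinite NIP field of characteristic $p$. Then $x\mapsto x^p-x$ maps $E$ onto $E$, and $E$ contains $\FF$.
\end{fact}

\subsection{Superstable Fields}

The next fact is needed only to pass from Theorem~\ref{main} to the superstable case. As usual, $\U$ is Lascar rank and $\oplus$ is the natural sum of ordinals.

\begin{fact}\label{ss}
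In a superstable structure the following hold.
\begin{enumerate}[(1)]
\item {\rm \cite{CS,Che}} An infinite definable division ring is an algebraically closed field.
\item {\rm \cite{BL}} The rank of an infinite definable field has the form $\omega^\gamma\cdot d$ with $1\leq d<\omega$.
\item {\rm \cite{BL}} If $H\leq G$ are definable groups, then
$$\U(H)+\U(G/H)\leq \U(G)\leq \U(H)\oplus \U(G/H).$$
In particular, if $\U(H)=\U(G)$ then $H$ has finite index.
\end{enumerate}
\end{fact}

\subsection{Points on Curves}

\begin{fact}\label{weil}
\begin{enumerate}[(1)]
\item {\rm (B\'ezout's inequality \cite{Hei})} Each irreducible component of an intersection of affine hypersurfaces has degree at most the product of their degrees.
\item {\rm (Weil's bound, in the form of \cite[Theorem 7.1]{CM})} Let $C$ be an absolutely irreducible affine curve of degree $D$ defined over $\FF_q$, where $q>4D^2$. Then
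$$\bigl|\,|C(\FF_q)|-q\,\bigr|\leq (D-1)(D-2)q^{1/2}+5D^{13/3}.$$
\end{enumerate}
\end{fact}

If $q\geq 16D^5$, the two error terms in (2) are at most $q/4$ and $5q/16$. So in that case $C(\FF_q)\neq\emptyset$.

\section{The Specific Context}\label{context}

No model theory is used in this section or the next. Fix an integer $s\geq 2$.

\begin{definition}\label{polys}
We define four polynomials over $\FF_p$:
\begin{align*}
f(T,X)&=X^{p^s}+X^p+TX, & u(T,Y)&=-Y-TY^p,\\
g(T,Y)&=T^{p^{s-1}}Y^{p^s}+Y^{p^{s-1}}+Y, &
\lambda(T,X,Y)&=XY+\sum_{l=0}^{s-1}\bigl(u(T,Y)X\bigr)^{p^l}.
\end{align*}
\end{definition}

Each is additive in $X$ and in $Y$, whenever that variable occurs. Up to a Frobenius twist, $g$ is the adjoint of $f$.

\begin{notation}\label{VW}
{\rm Let $t$ be transcendental over $\FF$, and let $\Gamma$ be the absolute Galois group of $\FF(t)$. Let $V$ and $W$ be the sets of roots of $f(t,X)$ and $g(t,Y)$. Both polynomials have degree $p^s$, and their derivatives are $t$ and $1$. So $V$ and $W$ are $\FF_p$-vector spaces of dimension $s$ on which $\Gamma$ acts.}
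\end{notation}

\begin{lemma}\label{pairing}
\begin{enumerate}[(1)]
\item As polynomials, $\lambda^p-\lambda=Y^pf-g^pX^{p^s}$.
\item The map $(x,y)\mapsto\lambda(t,x,y)$ is a $\Gamma$-invariant perfect pairing $V\times W\to\FF_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $u^{p^{s-1}}=Y-g$, and so $u^{p^s}=Y^p-g^p$. The sum in $\lambda^p-\lambda$ telescopes:
\begin{align*}
\lambda^p-\lambda&=X^pY^p-XY+u^{p^s}X^{p^s}-uX\\
&=X^pY^p+(Y^p-g^p)X^{p^s}+TY^pX\;=\;Y^pf-g^pX^{p^s}.
\end{align*}
This proves (1), and shows that $\lambda$ takes values in $\FF_p$ on $V\times W$. The pairing is biadditive, and it is invariant because $\Gamma$ fixes $t$ and $\FF_p$.

Let $y\in W$ be non-zero. Then $u(t,y)^{p^{s-1}}=y\neq 0$, so $\lambda(t,X,y)$ is a polynomial in $X$ of degree exactly $p^{s-1}$. It cannot vanish at all $p^s$ points of $V$. Thus $W$ embeds in the dual of $V$, and the dimensions agree.
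\end{proof}

\begin{lemma}\label{galois}
The image $G$ of $\Gamma$ in $\GL(V)$ contains $\SL(V)$.
\end{lemma}

\begin{proof}
The polynomial $X^{p^s-1}+X^{p-1}+t$ is monic of degree one in $t$, so it is irreducible over $\FF(t)$. Hence $G$ is transitive on $V-\{0\}$. Since the transvections generate $\SL(V)$, it suffices to find one subspace $L\subseteq V$ of dimension $1$ such that $G$ contains every map $x\mapsto x+h(x+L)$ with $h\in\Hom(V/L,L)$.

Embed $\FF(t)(V)$ over $\FF(t)$ in an algebraic closure of $\FF((t))$. This field has a valuation with $\val(t)=1$ and residue field $\FF$. Let $I$ be the Galois group of $\FF((t))(V)$ over $\FF((t))$; it is a subgroup of $G$. The elements of $V$ are integral, and the residue map $x\mapsto\bar x$ from $V$ to $\FF$ is additive and constant on $I$-orbits. The reduction of $f(t,X)$ is $X^{p^s}+X^p$, in which $0$ has multiplicity $p$. So the kernel $L$ of the residue map has exactly $p$ elements. The group $I$ preserves $L$ and acts trivially on $V/L$.

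Let $P$ be the subgroup of $I$ acting trivially on $L$. Its index divides $p-1$, and $\pi\mapsto\pi-1$ identifies it with a subspace of $\Hom(V/L,L)$. We claim that $P$ fixes no $x\in V-L$. Write $x=\bar x+w$, where $\bar x\in\FF-\{0\}$ and $\val(w)>0$. Since $\bar x^{p^s}+\bar x^p=0$, the equation $f(t,x)=0$ becomes
$$w^{p^s}+w^p=-t(\bar x+w).$$
Comparing valuations gives $p\val(w)=1$. So $p$ divides the degree of $x$ over $\FF((t))$. The degree of the fixed field of $P$ divides $p-1$, and the claim follows.

Thus the linear forms in $P$ have no common zero in $V/L$ other than $0$. Therefore $P=\Hom(V/L,L)$, as required.
\end{proof}

\section{Dual Frames and Finite Fields}\label{finite}

We keep the notation of Section~\ref{context}.

\begin{definition}
A {\em dual $k$-frame} is a tuple $(x_1,\dots,x_k,y_1,\dots,y_k)\in V^k\times W^k$ such that $\lambda(t,x_i,y_j)=\delta_{ij}$ for all $i,j$.
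\end{definition}

\begin{lemma}\label{frames}
If $1\leq k<s$, the dual $k$-frames form a single, non-empty, orbit of $\Gamma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{pairing}, we may identify $W$ with the dual of $V$ as a $\Gamma$-module. A dual $k$-frame then amounts to linearly independent vectors $x_1,\dots,x_k$ together with a complement to their span, namely the common kernel of the $y_j$. Such data exist, and $\GL(V)$ permutes them transitively. The complement is non-zero, so we can adjust the determinant on it. Hence $\SL(V)$ is transitive too, and Lemma~\ref{galois} applies.
\end{proof}

The point of the next proposition is that the bound on $n$ is linear in $s$ for fixed $k$. This is why we work with frames and not with the whole splitting field, whose degree is about $p^{s^2}$.

\begin{proposition}\label{points}
Let $1\leq k<s$ and $n\geq 24sk$. There are $t_0,x_1,\dots,x_k,y_1,\dots,y_k$ in $\FF_{p^n}$ such that, for all $i,j$,
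$$f(t_0,x_i)=0\quad\text{and}\quad\lambda(t_0,x_i,y_j)=\delta_{ij}.$$
\end{proposition}

\begin{proof}
Let $Z\subseteq\FF^{2k+2}$ be the algebraic set defined by
$$TT'=1,\qquad f(T,X_i)=0,\qquad g(T,Y_j)=0\qquad(1\leq i,j\leq k).$$
Over $\FF[T,T^{-1}]$, the polynomials $f$ and $g$ have invertible leading coefficients and invertible derivatives. So $Z$ is a finite \'etale cover of the punctured $T$-line. Its irreducible components are therefore curves, and they correspond to the orbits of $\Gamma$ on the generic fibre $V^k\times W^k$.

By Lemma~\ref{pairing}(1), each function $\lambda(T,X_i,Y_j)$ takes only values in $\FF_p$ on $Z$. So it is constant on each component. Hence the subset $C$ of $Z$ defined by the equations $\lambda(T,X_i,Y_j)=\delta_{ij}$ is a union of components. Its generic fibre is the set of dual $k$-frames. By Lemma~\ref{frames}, $C$ is a single component. Thus $C$ is an absolutely irreducible curve, and its equations have coefficients in $\FF_p$.

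The total degrees of $f$ and $g$ are at most $p^s$ and $p^{s+1}$. By Fact~\ref{weil}(1), the degree $D$ of $C$ satisfies
$$D\leq 2p^{sk}p^{(s+1)k}\leq p^{4sk}.$$
Then $p^n\geq p^{4sk}p^{20sk}\geq 16D^5$, and $C$ has a point over $\FF_{p^n}$ by Fact~\ref{weil}(2).
\end{proof}

We now show that every automorphism of $\FF$, other than the powers of Frobenius, enters the range of Proposition~\ref{points}. From here on $s$ is no longer fixed.

\begin{lemma}\label{approx}
Let $\sigma$ be an automorphism of $\FF$ that is not a power of Frobenius, and let $M$ be a positive integer. There are integers $n\geq 1$ and $s$ such that
$$M\leq|s|\leq n/M\qquad\text{and}\qquad\sigma=\phi^s\ \text{ on }\ \FF_{p^{pn}}.$$
\end{lemma}

\begin{proof}
Choose $n_0$ so that, on $\FF_{p^{n_0}}$, $\sigma$ differs from each of the finitely many $\phi^m$ with $|m|<M$. Put $Q=pM$ and $N=p\,n_0\,Q!$. Choose an integer $r$ with $\sigma=\phi^r$ on $\FF_{p^N}$. By Dirichlet's theorem, there are integers $j$ and $c$ with
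$$1\leq j\leq Q\qquad\text{and}\qquad |jr/N-c|\leq 1/Q.$$
Let $n=n_0Q!/j$, so that $pn=N/j$, and let $s=r-cpn$. Then $\FF_{p^{pn}}\subseteq\FF_{p^N}$, and $\sigma=\phi^r=\phi^s$ on the smaller field. Moreover,
$$|s|=pn\,|jr/N-c|\leq pn/Q=n/M.$$
Finally $n_0$ divides $n$, so $|s|\geq M$ by the choice of $n_0$.
\end{proof}

\section{The Classification}\label{class}

\subsection{The Action on Algebraic Elements}

An endomorphism of a field containing $\FF$ maps each finite subfield onto itself, so it restricts to an automorphism of $\FF$.

\begin{theorem}\label{algebraic}
Let $\sigma$ be an endomorphism of a field $K\supseteq\FF$. If the restriction of $\sigma$ to $\FF$ is not a power of Frobenius, then $(K,\sigma)$ has the independence property.
\end{theorem}

\begin{proof}
Consider the two formulas
\begin{align*}
\theta_{+1}(x;v,y)&:\quad(\exists z)\,[\,z^p-z=vx\ \wedge\ \sigma(z)-z+xy=0\,],\\
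\theta_{-1}(x;v,y)&:\quad(\exists z)\,[\,z^p-z=vx\ \wedge\ z-\sigma(z)+\sigma(xy)=0\,].
\end{align*}
For fixed $v$ and $y$, each defines an additive subgroup of $K$. When $x,y,z\in\FF$, the second equation of $\theta_\epsilon$ is equivalent to $\sigma^\epsilon(z)-z+xy=0$.

Fix $k\geq 1$. Apply Lemma~\ref{approx} with $M=24k$. This gives $n$, a sign $\epsilon$, and a positive integer $s$ such that $24k\leq s\leq n/(24k)$ and $\sigma^\epsilon=\phi^s$ on $\FF_{p^{pn}}$. Take $t_0,x_i,y_j\in\FF_{p^n}$ from Proposition~\ref{points} for this $s$, and put $v_j=u(t_0,y_j)$.

The equation $z^p-z=v_jx_i$ has $p$ roots in $K$, and all of them lie in $\FF_{p^{pn}}$. For each such root,
$$\sigma^\epsilon(z)-z+x_iy_j=z^{p^s}-z+x_iy_j=\sum_{l=0}^{s-1}(v_jx_i)^{p^l}+x_iy_j=\lambda(t_0,x_i,y_j)=\delta_{ij}.$$
So $\theta_\epsilon(x_i;v_j,y_j)$ holds in $(K,\sigma)$ if and only if $i\neq j$. That is, $\theta_\epsilon$ has a $k$-pattern. One of the two signs occurs for infinitely many $k$, and Lemma~\ref{pattern} finishes the proof.
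\end{proof}

\subsection{Infinite Fixed Fields}

It remains to treat an endomorphism that agrees with a power of Frobenius on $\FF$. No rank is available, so we use the independence property a second time.

\begin{lemma}\label{onto}
Let $\alpha$ and $\beta$ be commuting endomorphisms of a field $K$ such that $(K,\alpha,\beta)$ is NIP and $\alpha^k\neq\beta^k$ for all $k\geq 1$. Then $\alpha(x)-\beta(x)=1$ has a solution in $K$.
\end{lemma}

\begin{proof}
We may assume that $(K,\alpha,\beta)$ is $\omega$-saturated. Put $\gamma=\alpha\beta$ and $K_\infty=\bigcap_n\gamma^n(K)$. Both $\alpha$ and $\beta$ map the field $K_\infty$ into itself. Since $\gamma$ is injective, it maps $K_\infty$ onto itself. So $\alpha$ and $\beta$ restrict to automorphisms of $K_\infty$. Let $\tau$ be the automorphism $\alpha\beta^{-1}$ of $K_\infty$.

We claim that $\tau$ has infinite order. If $\alpha^k=\beta^k$ on $K_\infty$, then by saturation the same equation holds on $\gamma^n(K)$ for some $n$. This says that $\gamma^n\alpha^k=\gamma^n\beta^k$. Hence $\alpha^k=\beta^k$, contrary to hypothesis.

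Let $A$ be the additive group $\{\alpha(x)-\beta(x):x\in K\}$, and suppose $1\notin A$. For $c\in K_\infty$, taking $x=\beta^{-1}(c)$ shows that $\tau(c)\equiv c$ modulo $A$. Therefore, for $a,c\in K_\infty$ and $l\geq 0$,
\begin{equation}\label{cong}
a\,\tau^l(c)\equiv\tau^{-l}(a)\,c\pmod A.
\end{equation}

Fix $k$. Distinct automorphisms of a field are linearly independent, so there are $a_1,\dots,a_k\in K_\infty$ such that the matrix $(\tau^{-l}(a_j))_{0\leq l<k,\,1\leq j\leq k}$ is invertible. Choose $c_{il}\in K_\infty$ with $\sum_l\tau^{-l}(a_j)c_{il}=\delta_{ij}$, and put $x_i=\sum_l\tau^l(c_{il})$. By \eqref{cong}, $a_jx_i\equiv\delta_{ij}$ modulo $A$. So $a_jx_i\in A$ if and only if $i\neq j$. Thus the formula `$yx\in A$' has a $k$-pattern for every $k$, contradicting Lemma~\ref{pattern}.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $\sigma$ be an endomorphism of an infinite field $K$ of characteristic $p$, and suppose $(K,\sigma)$ is NIP.
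\begin{enumerate}[(1)]
\item There are integers $k\geq 1$ and $m$ such that $\sigma^k=\phi^{km}$.
\item If $K$ is separably closed, then $\sigma$ is a power of Frobenius.
\end{enumerate}
\end{theorem}

\begin{proof}
By Fact~\ref{ksw}, $K$ contains $\FF$. By Theorem~\ref{algebraic}, there is an integer $m$ with $\sigma=\phi^m$ on $\FF$. Write $m=b-a$ with $a,b\geq 0$, and put $\alpha=\sigma\phi^a$ and $\beta=\phi^b$. These are commuting definable endomorphisms of $K$. The definable subfield
$$E=\{x\in K:\alpha(x)=\beta(x)\}$$
contains $\FF$, so it is an infinite NIP field.

Suppose that $x\in K$ satisfies $\alpha(x)-\beta(x)=1$, and let $w=x^p-x$. Then $\alpha(w)-\beta(w)=1^p-1=0$, so $w\in E$. By Fact~\ref{ksw}, the polynomial $X^p-X-w$ has a root in $E$. Its roots differ by elements of $\FF_p$, so $x\in E$, which is absurd. Hence there is no such $x$. By Lemma~\ref{onto}, $\alpha^k=\beta^k$ for some $k\geq 1$. This proves (1).

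By (1), $\sigma\phi^{-m}$ is an automorphism of finite order of the perfect hull of $K$. If $K$ is separably closed, that hull is algebraically closed of characteristic $p$. By the Artin--Schreier theorem it has no non-trivial automorphism of finite order. This proves (2).
\end{proof}

For automorphisms there is a converse. So the classification of NIP fields with an automorphism in characteristic $p$ reduces entirely to that of pure NIP fields.

\begin{corollary}\label{converse}
Let $\sigma$ be an automorphism of an infinite field $K$ of characteristic $p$. Then $(K,\sigma)$ is NIP if and only if $\sigma=\tau\phi^m$, where $\tau$ is an automorphism of $K$ of finite order whose fixed field is NIP, and $m=0$ unless $K$ is perfect.
\end{corollary}

\begin{proof}
Suppose $(K,\sigma)$ is NIP, and take $k,m$ from Theorem~\ref{main}. If $m\neq0$, then $\phi^{km}=\sigma^k$ maps $K$ onto $K$, so $K$ is perfect. In either case $\tau=\sigma\phi^{-m}$ is a definable automorphism of $K$ of finite order, and its fixed field is NIP. Conversely, $K$ is a finite extension of the fixed field of $\tau$, and a choice of basis interprets $(K,\tau)$ in that field. The map $\phi^m$ is definable in $K$.
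\end{proof}

We can now answer Question~\ref{mainq}. The case of characteristic $0$ is Hrushovski's \cite{Hru89}; we include the short argument.

\begin{conclusion}\label{super}
Let $K$ be an infinite field definable in a superstable structure, and let $\sigma$ be a definable endomorphism of $K$. In characteristic $p$, $\sigma$ is a power of Frobenius. In characteristic $0$, $\sigma$ is the identity. In particular this holds in every structure of finite Morley rank, and so in every strongly minimal structure.
\end{conclusion}

\begin{proof}
By Fact~\ref{ss}(1), $K$ is algebraically closed. In characteristic $p$, apply Theorem~\ref{main}(2).

In characteristic $0$, the fixed field $E$ of $\sigma$ is infinite, so it too is algebraically closed. Suppose $E\neq K$. Then $K$ has infinite degree over $E$, and each power $E^j$ embeds definably in the additive group of $K$. Write $\U(K)=\omega^\gamma\cdot d$. By Fact~\ref{ss}(3), $\U(E)<\omega^\gamma$. The endomorphism $x\mapsto\sigma(x)/x$ of $K^\times$ has kernel $E^\times$. By Fact~\ref{ss}(3) again, its image has rank $\omega^\gamma\cdot d$, and so has finite index. Since $K^\times$ is divisible, the map is onto. Choose $x\neq 0$ with $\sigma(x)=-x$. Then $x^2\in E$, so $x\in E$, a contradiction.
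\end{proof}

\begin{remark}\label{nomu}
{\rm In the strongly minimal case one can see exactly where a construction in the style of \cite{BP} would fail. Suppose $(K,\sigma)$ were strongly minimal of characteristic $p$, with $\sigma$ not a power of Frobenius. No $\sigma\phi^{-m}$ could have an infinite fixed field, so Lemma~\ref{approx} would apply to $\sigma$ on $\FF$. For each $t\in K$, the solutions of
$$\sigma(x)+x^p+tx=0$$
form a proper subgroup of $K$, hence a finite one. Strong minimality bounds its size independently of $t$, just as it bounds the length of the lines of a linear space in \cite[Section 2.1]{BP}. But, after replacing $\sigma$ by $\sigma^{-1}$ if necessary, Proposition~\ref{points} gives for every $k$ a value of $t$ with at least $p^k$ solutions. The line length of a strongly minimal Steiner system can be prescribed. The corresponding number for a difference field cannot be.}
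\end{remark}

\section{Further Context}\label{further}

We first return to linear spaces, and then turn to linear groups and to the limits of Theorem~\ref{main}.

\begin{corollary}\label{plane}
Let $\Pi$ be an infinite Desarguesian projective plane and let $h$ be a collineation of $\Pi$. If $(\Pi,h)$ is superstable, then $h$ is definable in $\Pi$.
\end{corollary}

\begin{proof}
After naming a quadrangle, $\Pi$ defines its coordinate division ring $K$ and the coordinates of its points. By Fact~\ref{ss}(1), $K$ is a field. By the fundamental theorem of projective geometry, $h$ is the composite of a linear collineation and the map induced on coordinates by an automorphism $\sigma$ of $K$. The linear collineation is definable in $\Pi$, so $\sigma$ is definable in $(\Pi,h)$. By Conclusion~\ref{super}, $\sigma$ is definable in $K$.
\end{proof}

Call a map {\em constructible} if it is definable in the pure field $K$.

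\begin{theorem}\label{reps}
Let $K$ be an algebraically closed field of characteristic $p$ in an NIP structure, and let $H$ be a connected semisimple algebraic group over $K$. Then every definable homomorphism $\rho\colon H(K)\to\GL_n(K)$ is constructible.
\end{theorem}

\begin{proof}
First let $H=\SL_2$. Put $e(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $h(a)=\left(\begin{smallmatrix}a&0\\0&a^{-1}\end{smallmatrix}\right)$. We show that $x\mapsto\rho(e(x))$ is constructible.

The matrices $\rho(e(x))$ commute and have order dividing $p$, so they are unipotent. The matrices $\rho(h(a))$ commute and are $p^n$-th powers, so they are semisimple. They normalize the group of all $\rho(e(x))$, and so preserve its chain of iterated fixed spaces. Hence, in a suitable basis, $\rho(h(a))$ is diagonal with entries $\chi_i(a)$, and $\rho(e(x))=(c_{ij}(x))$ is upper unitriangular.

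We prove by induction on $j-i>0$ that $c=c_{ij}$ is constructible. Conjugating by $h(a)$ gives
$$c(a^2x)=\chi_i(a)\chi_j(a)^{-1}c(x).$$
Every element of $K$ is a square, and $c(0)=0$. So either $c$ is identically zero, or $c(1)\neq0$ and $\psi=c/c(1)$ is multiplicative. In the second case consider
$$B(x,y)=c(x+y)-c(x)-c(y)=\sum_{i<l<j}c_{il}(x)c_{lj}(y).$$
This function is constructible by induction. If it is identically zero, then $\psi$ is a definable field endomorphism, and so a power of Frobenius by Theorem~\ref{main}(2). Otherwise choose $x_0,y_0$ with $B(x_0,y_0)\neq0$. Then $\psi(a)=B(ax_0,ay_0)/B(x_0,y_0)$. Either way $c$ is constructible.

For general $H$, each root subgroup is the image of $\{e(x):x\in K\}$ under a morphism $\SL_2\to H$. So $\rho$ is constructible on each root subgroup. The group $H$ is a product of finitely many root subgroups, with repetitions \cite[7.5 and 27.5]{Hum}. Therefore the graph of $\rho$ is constructible.
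\end{proof}

In particular, every definable automorphism of $H(K)$ is constructible. Theorem~\ref{reps} also sharpens the following result of Poizat.

\begin{fact}[\cite{Poi01}]\label{poizat}
Let $K$ be a field of finite Morley rank and characteristic $p$. Every infinite simple definable subgroup of $\GL_n(K)$ is definably isomorphic to an algebraic group over $K$.
\end{fact}

Fact~\ref{poizat} leaves room for a twisted embedding, such as the graph of a field automorphism acting on a simple matrix group. There are no such embeddings other than the algebraic ones.

\begin{corollary}\label{closed}
Let $K$ be a field of finite Morley rank and characteristic $p$. Every simple definable subgroup of $\GL_n(K)$ is Zariski closed.
\end{corollary}

\begin{proof}
We may assume that the subgroup is infinite. By Fact~\ref{poizat}, it is the image of a simple algebraic group under a definable homomorphism. By Theorem~\ref{reps} it is constructible, and a constructible subgroup is closed.
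\end{proof}

\begin{remark}
{\rm We compare Theorem~\ref{main} with the known tame difference fields.
\begin{enumerate}[(i)]
\item NIP cannot be replaced by simplicity. Existentially closed difference fields are supersimple \cite{CH}, and their automorphisms satisfy no equation $\sigma^k=\phi^{km}$.
\item The theorem fails in characteristic $0$. The fraction field of the Witt vectors over $\FF$, with the lift of Frobenius, is NIP \cite{Rid}, and this automorphism has infinite order.
\item The automorphism of finite order in Corollary~\ref{converse} does occur. The Hahn field $\FF((t^{\ZZ[1/p]}))$ is NIP \cite{JS} and has cyclic extensions of every degree prime to $p$.
\end{enumerate}}
\end{remark}

In characteristic $0$, Conclusion~\ref{super} and the Witt vectors leave one case undecided.

\begin{question}
Is there an algebraically closed field of characteristic $0$ with a non-trivial automorphism $\sigma$ such that $(K,\sigma)$ is stable?
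\end{question}

Our proof depends on the fact that $\sigma$ acts on each finite field by an exponent $p^s$, which Lemma~\ref{approx} can make small. It does not extend to arbitrary endomorphisms or subgroups of $K^\times$. In particular, it does not decide whether a field of finite Morley rank and characteristic $p$ can have an infinite proper definable multiplicative subgroup. Wagner \cite{Wag03} excludes this if there are infinitely many primes of the form $(p^n-1)/(p-1)$; for recent work on such subgroups see \cite{Green}.

\begin{question}
Let $K$ be a field of finite Morley rank and characteristic $p$. Is every definable endomorphism of $K^\times$ of the form $x\mapsto x^r$ with $r\in\ZZ[1/p]$?
\end{question}

\begin{thebibliography}{BHMW09}

\bibitem[Abh94]{Abh} S.~S. Abhyankar, Nice equations for nice groups, {\em Israel J. Math.} 88 (1994), 1--23.

\bibitem[Bal94]{Bal94} J.~T. Baldwin, An almost strongly minimal non-Desarguesian projective plane, {\em Trans. Amer. Math. Soc.} 342 (1994), 695--711.

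\bibitem[BH00]{BH} J.~T. Baldwin and K.~Holland, Constructing $\omega$-stable structures: rank 2 fields, {\em J. Symbolic Logic} 65 (2000), 371--391.

\bibitem[BP21]{BP} J.~T. Baldwin and G.~Paolini, Strongly minimal Steiner systems I: existence, {\em J. Symbolic Logic} 86 (2021), 1486--1507.

\bibitem[BS76]{BS} J.~T. Baldwin and J.~Saxl, Logical stability in group theory, {\em J. Austral. Math. Soc.} 21 (1976), 267--276.

\bibitem[BHMW09]{BHMW} A.~Baudisch, M.~Hils, A.~Martin-Pizarro and F.~O. Wagner, Die b\"ose Farbe, {\em J. Inst. Math. Jussieu} 8 (2009), 415--443.

\bibitem[BMZ07]{BMZ} A.~Baudisch, A.~Martin-Pizarro and M.~Ziegler, Red fields, {\em J. Symbolic Logic} 72 (2007), 207--225.

\bibitem[BL86]{BL} C.~Berline and D.~Lascar, Superstable groups, {\em Ann. Pure Appl. Logic} 30 (1986), 1--43.

\bibitem[CM06]{CM} A.~Cafure and G.~Matera, Improved explicit estimates on the number of solutions of equations over a finite field, {\em Finite Fields Appl.} 12 (2006), 155--185.

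\bibitem[CH99]{CH} Z.~Chatzidakis and E.~Hrushovski, Model theory of difference fields, {\em Trans. Amer. Math. Soc.} 351 (1999), 2997--3071.

\bibitem[Che78]{Che} G.~Cherlin, Super stable division rings, in {\em Logic Colloquium '77}, North-Holland, 1978, 99--111.

\bibitem[CS80]{CS} G.~Cherlin and S.~Shelah, Superstable fields and groups, {\em Ann. Math. Logic} 18 (1980), 227--270.

\bibitem[Elk99]{Elk} N.~D. Elkies, Linearized algebra and finite groups of Lie type I, in {\em Applications of Curves over Finite Fields}, Contemp. Math. 245, 1999, 77--107.

\bibitem[Gr26]{Green} From Ax--Schanuel to green fields in positive characteristic, preprint, arXiv:2612.38613, 2026.

\bibitem[Hei83]{Hei} J.~Heintz, Definability and fast quantifier elimination in algebraically closed fields, {\em Theoret. Comput. Sci.} 24 (1983), 239--277.

\bibitem[HHYZ24]{HHYZ} M.~Hils, E.~Hrushovski, J.~Ye and T.~Zou, Lang--Weil type estimates in finite difference fields, preprint, 2024.

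\bibitem[Hru89]{Hru89} E.~Hrushovski, On superstable fields with automorphisms, in {\em The Model Theory of Groups}, Notre Dame Math. Lectures 11, 1989, 186--191.

\bibitem[Hru92]{Hru92} E.~Hrushovski, Strongly minimal expansions of algebraically closed fields, {\em Israel J. Math.} 79 (1992), 129--151.

\bibitem[Hru93]{Hru93} E.~Hrushovski, A new strongly minimal set, {\em Ann. Pure Appl. Logic} 62 (1993), 147--166.

\bibitem[Hum75]{Hum} J.~E. Humphreys, {\em Linear Algebraic Groups}, Springer, 1975.

\bibitem[JS20]{JS} F.~Jahnke and P.~Simon, NIP henselian valued fields, {\em Arch. Math. Logic} 59 (2020), 167--178.

\bibitem[KSW11]{KSW} I.~Kaplan, T.~Scanlon and F.~O. Wagner, Artin--Schreier extensions in NIP and simple fields, {\em Israel J. Math.} 185 (2011), 141--153.

\bibitem[Poi87]{PoiBook} B.~Poizat, {\em Groupes stables}, Nur al-Mantiq wal-Ma'rifah, 1987; English translation, Amer. Math. Soc., 2001.

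\bibitem[Poi01]{Poi01} B.~Poizat, Quelques modestes remarques \`a propos d'une cons\'equence inattendue d'un r\'esultat surprenant de Monsieur Frank Olaf Wagner, {\em J. Symbolic Logic} 66 (2001), 1637--1646.

\bibitem[Poo96]{Poo} B.~Poonen, Fractional power series and pairings on Drinfeld modules, {\em J. Amer. Math. Soc.} 9 (1996), 783--812.

\bibitem[Rid17]{Rid} S.~Rideau, Some properties of analytic difference valued fields, {\em J. Inst. Math. Jussieu} 16 (2017), 447--499.

\bibitem[Wag01]{Wag01} F.~O. Wagner, Fields of finite Morley rank, {\em J. Symbolic Logic} 66 (2001), 703--706.

\bibitem[Wag03]{Wag03} F.~O. Wagner, Bad fields in positive characteristic, {\em Bull. London Math. Soc.} 35 (2003), 499--502.

\end{thebibliography}

\end{document}
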